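\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\T{{\mathbb T}}
\def\II{{\mathbb I}}
\def\ep{\varepsilon}
\def\om{\omega}
\def\wom{\widehat\omega}
\def\G{\Gamma}
\def\La{{\mathcal L}}
\def\Ea{{\mathcal E}}
\def\Na{{\mathcal N}}
\def\ol{\overline}
\def\prf{\noindent{\bf Proof:\ }}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}

\begin{document}

\title[Fourier's law at high temperature]
{Fourier's law for a Hamiltonian lattice model \\
with mean-field disorder at high temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a lattice of Newtonian particles in $\R^N$, with nearest neighbors
interacting through Gaussian random potentials, in the limit $N\to\infty$.
At high temperature we prove that the isolated system relaxes to thermal
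equilibrium, that its energy profile follows a non-linear heat equation on the
diffusive scale, and that a chain between two reservoirs obeys Fourier's law,
with an explicit conductivity. No noise or external force acts in the bulk, and
the strength of the interaction is kept fixed.
\end{abstract}

\maketitle

\section{Introduction}

The derivation of Fourier's law from Hamilton's equations is one of the oldest
open problems of non-equilibrium statistical mechanics (see the surveys
\cite{BLR,LLP}). One looks for a lattice of interacting particles whose energy
obeys a heat equation on the diffusive scale, and in which a bar of length $L$
placed between two reservoirs carries a current of order $1/L$. We establish
both properties for particles which have a large number $N$ of components and
interact through random potentials, when the limit $N\to\infty$ is taken first.

Specifically, for $L\ge3$ let $\Lambda$ be either the torus $(\Z/L\Z)^d$, with
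$\partial=\emptyset$, or the chain $\{1,\ldots,L\}$, with $d=1$ and
$\partial=\{1,L\}$. Each site $x$ has a position $q_x\in\R^N$ and a momentum
$p_x\in\R^N$. For a nearest neighbor bond $\ell=\{x,y\}$ we write
$q_\ell=(q_x,q_y)$, and we consider the Hamiltonian
\begin{equation}\label{ham}
H=\frac12\sum_x|p_x|^2+\sum_\ell V_\ell(q_\ell),\qquad
\E\,V_\ell(X)V_\ell(X')=N\ep\exp\Big(-\frac{|X-X'|^2}{2N}\Big),
\end{equation}
where the $V_\ell$ are independent centered Gaussian fields on $\R^{2N}$, which
do not depend on time. The dynamics is
\begin{equation}\label{dyn}
dq_x=p_x\,dt,\qquad
dp_x=-\nabla_{q_x}H\,dt-\gamma_xp_x\,dt+\sqrt{2\gamma_xT_x}\,dB_x,\qquad
\gamma_x=\ep\,1_{x\in\partial},
\end{equation}
for independent Brownian motions $B_x$ in $\R^N$. On the torus these are
Hamilton's equations. In the chain, the two end points are coupled to
reservoirs at temperatures $T_1$ and $T_L$. We start at $q(0)=0$, with
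independent centered Gaussian $p_x(0)$ of covariance $T_x\,{\rm Id}$, which are
independent of the potentials. This state is out of equilibrium even when $T_x$
is constant. The quantities of interest are the \emph{momentum correlation},
the \emph{potential energy} of a bond, and the \emph{power} that a bond
delivers to one of its ends,
\begin{gather*}
C^N_x(s,t)=\frac1N\langle p_x(s),p_x(t)\rangle,\qquad
U^N_\ell(t)=\frac1NV_\ell(q_\ell(t)),\\
W^N_{\ell,x}(t)=-\frac1N\langle\nabla_{q_x}V_\ell(q_\ell(t)),p_x(t)\rangle .
\end{gather*}

Fourier's law fails for harmonic crystals \cite{RLL}, and is known for various
lattices with noise at every site \cite{BO,BLL}. For dynamics without such
noise the available results are of three kinds. In the first, the interaction
is sent to zero. Dolgopyat and Liverani \cite{DL} obtain in this way a
stochastic energy exchange model from weakly coupled geodesic flows, while
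fluid equations which include heat conduction are derived for hard spheres in
the low density limit in \cite{BGS,DHM}. In the second, the hierarchy of
moment equations is truncated, as done for anharmonic crystals by Bricmont and
Kupiainen \cite{BK}. In the third, due to Canestrari, Liverani and Olla
\cite{CLO}, the heat equation is derived for a deterministic chain which is
driven by an external chaotic force. We know of no earlier derivation for an
isolated non-linear Hamiltonian lattice at fixed interaction strength.

Disordered models with many components per site are natural candidates,
because their correlation and response functions satisfy closed equations as
$N\to\infty$. In the physics literature, energy diffusion is found from such
equations for chains of quantum Sachdev--Ye--Kitaev models \cite{GQS,SJB}, and
the thermalization of an isolated classical spin glass is studied numerically
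in \cite{CLN}. The equations for a Langevin particle in a potential such as
$V_\ell$ appear in \cite{CL,FM}. On the rigorous side, closed equations are
derived for spherical spin glasses in \cite{BDG,DS}, and their high
temperature relaxation is established by Dembo, Guionnet and Mazza \cite{DGM}
(see \cite{AB} for two non-reciprocally coupled systems). In these rigorous
works every degree of freedom is in contact with a heat bath, so the energy is
not conserved.

The closed equations for \eqref{dyn} involve symmetric functions $C_x(s,t)$
and \emph{response functions} $R_x(s,t)$, $s\ge t\ge0$, with $R_x(t,t)=1$.
Given these, set
\begin{align}
b_\ell(s,t)&=\ep\exp\Big(-\frac12\sum_{y\in\ell}\int_t^s\!\!\int_t^sC_y(u,w)\,du\,dw\Big),\label{defb}\\
\G_\ell(s,t)&=\int_0^tb_\ell(s,u)\sum_{y\in\ell}\int_u^sR_y(w,u)\,dw\,du,\qquad s\ge t,\label{defG}
\end{align}
with $b_x=\sum_{\ell\ni x}b_\ell$ and $\G_x=\sum_{\ell\ni x}\G_\ell$. The
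equations are
\begin{align}
\partial_sR_x(s,t)&=-\gamma_xR_x(s,t)-\int_t^s\G_x(s,u)R_x(u,t)\,du,\label{eqR}\\
C_x(s,t)&=T_xP_x(s,t)+\int_0^s\!\!\int_0^tR_x(s,u)b_x(u,w)R_x(t,w)\,dw\,du,\label{eqC}
\end{align}
where $P_x(s,t)=R_x(s,0)R_x(t,0)+2\gamma_x\int_0^{s\wedge t}R_x(s,u)R_x(t,u)du$.
We derive them in Section \ref{sec-lim}.

\begin{prop}\label{prop-lim}
For any $\Lambda$, $\ep>0$ and positive $(T_x)$, the system
\eqref{defb}--\eqref{eqC} has a unique continuous solution. As $N\to\infty$,
the functions $C^N_x$, $U^N_\ell$ and $W^N_{\ell,x}$ converge in probability,
uniformly on compacts, to $C_x$, to $U_\ell(t)=-\G_\ell(t,t)$, and to
\begin{equation}\label{defW}
W_{\ell,x}(t)=\int_0^t\big[b_\ell(t,u)R_x(t,u)-\G_\ell(t,u)C_x(t,u)\big]du .
\end{equation}
\end{prop}

The limiting \emph{kinetic temperature}, \emph{energy} and \emph{current} from
$x$ to $y$ across $\ell=\{x,y\}$ are thus
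$$
K_x(t)=C_x(t,t),\qquad E_x=\frac12K_x+\frac12\sum_{\ell\ni x}U_\ell,\qquad
j_{xy}=\frac12(W_{\ell,y}-W_{\ell,x}),
$$
and they satisfy the balance equation
\begin{equation}\label{balance}
E_x'=-\sum_{y\sim x}j_{xy}+\gamma_x(T_x-K_x).
\end{equation}

Hereafter we fix $0<T_-\le T_+<\infty$, assume that $T_x\in[T_-,T_+]$ for all
$x$, and set $\II=[T_-,2T_+]$. We say that $\ep$ is \emph{small} if
$\ep\le\ep_0(d,T_-,T_+)$. Except in Section \ref{sec-lim}, the positive
constants $c$ and those implicit in $O(\cdot)$ depend only on $d$ and $T_\pm$.
In particular, neither $\ep_0$ nor $c$ depends on $L$. On the torus, a change
of the unit of time turns $(\ep,T_x)$ into $(\lambda^2\ep,\lambda T_x)$, so
small $\ep$ amounts to high temperature at a given ratio $T_+/T_-$.

In Section \ref{sec-pos} we prove that the memory of the system decays
exponentially, and that the ratio $C_x/R_x$ obeys a maximum principle.

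\begin{prop}\label{prop-pos}
If $\ep$ is small, then for all $x$, $\ell$ and $s\ge t\ge0$,
\begin{gather}
e^{-c\ep(s-t)}\le R_x(s,t)\le1,\qquad
T_-\le\frac{C_x(s,t)}{R_x(s,t)}\le T_++c\ep\le 2T_+,\label{maxp}\\
0\le T_-\G_\ell(s,t)\le b_\ell(s,t)\le c\ep e^{-8(s-t)}.\label{decay}
\end{gather}
\end{prop}

In equilibrium at temperature $T$ one expects the fluctuation-dissipation
(FDT) relation $C_x=TR_x$, with $R_x(s,t)=\rho_T(s-t)$ the solution, started at
$\rho_T(0)=1$, of
\begin{equation}\label{fdt}
\begin{split}
\rho_T'(\tau)&=-2d\int_0^\tau k_T(\tau-u)\rho_T(u)du,\\
k_T(\tau)&=\frac\ep T\exp\Big(-2T\int_0^\tau(\tau-u)\rho_T(u)du\Big).
\end{split}
\end{equation}
Tilting the law of $V_\ell$ by the Gibbs weight $e^{-V_\ell(q_\ell)/T}$ moves
the mean of $V_\ell(q_\ell)/N$ to $-\ep/T$. We accordingly define the
equilibrium energy, the conductivity and its primitive by
\begin{equation}\label{kappa}
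\Ea(T)=\frac T2-\frac{d\ep}T,\qquad
\kappa(T)=\frac12\int_0^\infty k_T(\tau)\rho_T(\tau)d\tau,\qquad
\Phi(T)=\int_{T_-}^T\kappa(u)du .
\end{equation}
By Lemma \ref{lem-fdt}, for small $\ep$ the function $\kappa$ is positive and
Lipschitz on $\II$, and
$\kappa(T)=\frac{\sqrt\pi}4\ep T^{-3/2}(1+O(\ep))$. Our main results, proved in
Section \ref{sec-main}, hold at each fixed small $\ep$. The first is the
approach to equilibrium of the isolated system.

\begin{theo}\label{thm-eq}
Let $\Lambda$ be the torus and $\ep$ be small. Define $T_*$ by
$\Ea(T_*)=\frac1{2|\Lambda|}\sum_xT_x$. Then, for all $t\ge0$,
$$
\frac1{|\Lambda|}\sum_x(K_x(t)-T_*)^2\le c\exp\Big(-\frac{\ep t}{cL^2}\Big).
$$
Further, as $t\to\infty$ with $\tau\ge0$ fixed, $U_\ell(t)\to-\ep/T_*$,
$R_x(t+\tau,t)\to\rho_{T_*}(\tau)$ and $C_x(t+\tau,t)\to T_*\rho_{T_*}(\tau)$.
\end{theo}

The second is the heat equation. Let $\T^d=\R^d/\Z^d$, and let ${\bf e}_i$ be
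the coordinate vectors.

\begin{theo}\label{thm-heat}
Let $\Lambda$ be the torus, $\ep$ be small, and $T_x=T^0(x/L)$ for a continuous
$T^0:\T^d\to[T_-,T_+]$. There is a unique $\II$-valued weak solution
$\Theta(t,z)$ of
\begin{equation}\label{heat}
\partial_t\Ea(\Theta)=\Delta\Phi(\Theta)={\rm div}\big(\kappa(\Theta)\nabla\Theta\big),
\qquad \Ea(\Theta(0,\cdot))=\tfrac12T^0 .
\end{equation}
For any $t_*<\infty$, as $L\to\infty$ and with $x=\lfloor Lz\rfloor$,
$$
K_x(L^2t)\to\Theta(t,z),\qquad E_x(L^2t)\to\Ea(\Theta(t,z)),\qquad
L\,j_{x,x+{\bf e}_i}(L^2t)\to-\kappa(\Theta)\partial_i\Theta(t,z)
$$
in $L^2([0,t_*]\times\T^d)$. The first two limits are strong and the third is
weak.
\end{theo}

The third is Fourier's law between reservoirs, for temperature differences
which need not be small.

\begin{theo}\label{thm-four}
Let $\Lambda$ be the chain and $\ep$ be small. For $1\le x<L$,
$$
\limsup_{t\to\infty}\Big|\frac{L-1}t\int_0^tj_{x,x+1}(s)ds-\int_{T_L}^{T_1}\kappa(T)dT\Big|
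\le\frac{c\ep|T_1-T_L|}{\sqrt L}.
$$
The same bound applies to the difference between $\frac1t\int_0^t\Phi(K_x(s))ds$
and $\frac{L-x}{L-1}\Phi(T_1)+\frac{x-1}{L-1}\Phi(T_L)$.
\end{theo}

The strategy comes from \cite{DGM}. There, positivity gives exponential decay
of the memory kernels, this decay makes the two-time equations a contraction
uniformly in time, and the FDT relation follows. The functions $Z$ and $I$
below are the analogs of the functions $G$ and $I$ which measure the violation
of FDT in \cite[Section 6]{DGM}. Two steps of that scheme have to be changed.
First, the integral in \eqref{eqR} has the opposite sign, so an expansion over
non-crossing pairings as in \cite{DGM,GM} would alternate. We use instead an
expansion with non-negative kernels for $C_x-TR_x$, together with a
non-oscillation argument of the type familiar for delay equations. Second, the
conservation of energy rules out a contraction for the full system. We
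contract only the deviation from local equilibrium, and thereby bound it by
the temperature gradient (Section \ref{sec-loc}). The current is then a
discrete gradient up to a quadratic error (Section \ref{sec-cur}), the
situation in which hydrodynamic limits are most easily obtained (c.f.
\cite{KL}). The idea that the ratio of correlation to response is a
temperature which directs the flow of heat is taken from \cite{CKP}.

We note that by Proposition \ref{prop-lim}, Theorem \ref{thm-heat} also holds
in probability for the particle system \eqref{dyn}, whenever $N\ge N_0(L)$ for
a suitable function $N_0$. Our proofs do not apply at fixed $N$, where the
problem remains open, nor at low temperature.

\section{Limiting dynamics}\label{sec-lim}

In this section times range over a fixed interval $[0,t_*]$, and the constants
$c$ may depend on everything except $N$. Let
$\La_xf(s)=f'(s)+\gamma_xf(s)+\int_0^s\G_x(s,u)f(u)du$. Equation \eqref{eqR}
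states that $R_x$ is the fundamental solution of $\La_x$, that is,
\begin{equation}\label{duh}
\La_xf=h\quad\Longleftrightarrow\quad f(s)=R_x(s,0)f(0)+\int_0^sR_x(s,u)h(u)du .
\end{equation}
The same formula holds with any other initial time in place of $0$. Thus
\eqref{eqC} is equivalent to $C_x(0,t)=T_xR_x(t,0)$ together with
\begin{equation}\label{eqC2}
\La_xC_x(\cdot,t)(s)=\int_0^tb_x(s,u)R_x(t,u)du+2\gamma_xT_xR_x(t,s)1_{s<t}.
\end{equation}

We first localize the dynamics. For $M\ge2$ set
$$
\|V\|_M=\sup_{|X|\le M\sqrt N}\big(N^{-1/2}|\nabla V(X)|+\|\nabla^2V(X)\|_{\rm op}\big).
$$
The $k$-th derivatives of $V_\ell$ in unit directions have variance at most
$c_kN^{1-k}$. Hence $\|h\|_M\le cN^{-1/2}$ for every $h$ of unit norm in the
Cameron--Martin space of $V_\ell$. For the same reason, the Gaussian processes
$N^{-1/2}\partial_vV_\ell(X)$ and $\partial_v^2V_\ell(X)$, $|v|\le1$, have
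$L^2$-diameter at most $cN^{-1/2}$, and are $cN^{-1/2}$-Lipschitz in $L^2$ as
functions of $(X/\sqrt N,v)\in\R^{4N}$. Dudley's entropy bound therefore gives
$\E\|V_\ell\|_M\le c\sqrt{\log M}$, with $c$ independent of $M$. (For this
bound, and for the concentration, Poincar\'e and integration by parts formulas
for Gaussian measures used below, see \cite{Bog}.) In particular, the forces
almost surely grow sub-linearly, so \eqref{dyn} has a global solution. The
variable
$$
\Na=\sum_\ell\|V_\ell\|_M+N^{-1/2}\big(|p(0)|+\sup_{t\le t_*}|B(t)|\big)
$$
has mean at most $A=c\sqrt{\log M}$ and is $cN^{-1/2}$-Lipschitz in the
Cameron--Martin directions of $(V,p(0),B)$. Consequently, the cutoff
$\phi=1\wedge(3-\Na/A)_+$ equals $1$ with probability at least $1-e^{-N/c}$.

As in \cite{BDG}, we read off the response from the correlation with a
Brownian motion. To this end, we replace the amplitude $\sqrt{2\gamma_xT_x}$
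in \eqref{dyn} by $\sigma_x=\sqrt{2\gamma_xT_x}+N^{-1/4}$ at every site. On
$\{\Na<4A\}$, both dynamics satisfy $|p|\le cA\sqrt N$ for as long as
$|q|\le M\sqrt N$. We can thus fix $M$ so large that $|q|<M\sqrt N$ up to time
$t_*$. By Gronwall's lemma the two trajectories then differ by at most
$cN^{1/4}$, so the values of $C^N$, $U^N$ and $W^N$ differ by at most
$cN^{-1/4}$. It hence suffices to treat the modified dynamics, as we do in the
rest of this section.

For $s\ge u$, let ${\sf R}(s,u)=\partial p(s)/\partial p(u)$ and
${\sf X}(s,u)=\partial q(s)/\partial p(u)=\int_u^s{\sf R}(w,u)dw$ be the
Jacobian matrices of the flow. On $\{\Na<4A\}$ they are bounded and Lipschitz
in $(s,u)$, in operator norm and uniformly in $N$. A variation $(h,\pi,\eta)$
of $(\sum_\ell V_\ell,p(0),B)$ changes $p(s)$, to first order, by
\begin{equation}\label{var}
{\sf R}(s,0)\pi+\int_0^s{\sf R}(s,u)\big[\sigma\eta'(u)-\nabla h(q(u))\big]du ,
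\end{equation}
and it changes $q(s)$ by the same expression with ${\sf X}$ in place of
${\sf R}$. Set
$$
R^N_x=\frac1N{\rm tr}\,{\sf R}_{xx},\qquad
Q^N_x(s,t)=\frac1N\langle p_x(s),B_x(t)\rangle,\qquad \ol f=\E[\phi f],
$$
and define $b^N_\ell$ and $\G^N_\ell$ by \eqref{defb}--\eqref{defG} with
$(C^N,R^N)$ in place of $(C,R)$. Note that
$b^N_\ell(s,t)=\ep\exp(-|q_\ell(s)-q_\ell(t)|^2/2N)$. If $f$ is one of
$C^N_x(s,t)$, $Q^N_x(s,t)$ and $W^N_{\ell,x}(t)$, then $\phi f$ is bounded, and
by \eqref{var} its Cameron--Martin gradient has norm at most $cN^{-1/2}$. By
the Poincar\'e inequality,
\begin{equation}\label{conc}
\E\big[\phi\,|f-\ol f|\big]\le cN^{-1/2}.
\end{equation}

\begin{lem}\label{lem-ibp}
Uniformly in $s$ and $t$, up to errors of size $O(1/N)$,
\begin{equation}\label{ibp1}
\ol{C^N_x}(s,0)=T_x\ol{R^N_x}(s,0),\qquad
\ol{Q^N_x}(s,t)=\sigma_x\int_0^{s\wedge t}\ol{R^N_x}(s,u)du,
\end{equation}
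and for $\ell\ni x$ and $\zeta=p_x(t)$,
\begin{equation}\label{ibp2}
-\frac1N\ol{\langle\nabla_{q_x}V_\ell(q_\ell(s)),\zeta\rangle}
=\int_0^t\ol{b^N_\ell(s,u)R^N_x(t,u)}\,du
-\frac1N\int_0^s\ol{\G^N_\ell(s,u)\langle p_x(u),\zeta\rangle}\,du .
\end{equation}
The last formula also holds for $\zeta=B_x(t)$, without the first integral.
\end{lem}

\prf We integrate by parts. The gradient of $\phi$ has norm at most
$cN^{-1/2}$, and each time it is paired with a vector of norm at most
$c\sqrt N$. After division by $N$ it thus contributes $O(1/N)$. Now
\eqref{ibp1} follows from \eqref{var}, by integrating over $p_x(0)$ and over
$B_x$.

For \eqref{ibp2}, write $V_\ell=\sum_k\xi_kh_k$, with independent standard
Gaussian $\xi_k$ and an orthonormal basis $(h_k)$ of the Cameron--Martin space.
For $D=X-X'$ and $b=\ep e^{-|D|^2/2N}$, differentiating the covariance in
\eqref{ham} gives
\begin{align*}
\sum_k\partial_ih_k(X)\partial_mh_k(X')&=b\Big(\delta_{im}-\frac{D_iD_m}N\Big),\\
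\sum_k\partial_i\partial_jh_k(X)\partial_mh_k(X')&=
-\frac bN\Big(D_i\delta_{jm}+D_j\delta_{im}+D_m\delta_{ij}-\frac{D_iD_jD_m}N\Big).
\end{align*}
Regard $\zeta$ as a vector of $\R^{2N}$ supported on the block $x$, and
integrate $\sum_k\xi_k\phi\langle\nabla h_k(q_\ell(s)),\zeta\rangle$ by parts.
We use the preceding identities at $X=q_\ell(s)$ and $X'=q_\ell(u)$, where
$|D|\le c\sqrt N$. By \eqref{var} and the first identity, the derivative of
$\zeta=p_x(t)$ contributes $-N\int_0^tb^N_\ell(s,u)R^N_x(t,u)du+O(1)$, whereas
$B_x(t)$ does not depend on $\xi_k$. The derivative of $q_\ell(s)$ contributes
the integral over $u\in[0,s]$ of the second identity, contracted with
$-\zeta_i{\sf X}_{jm}(s,u)$. As ${\sf X}$ is bounded in operator norm, only the
term $D_i\delta_{jm}$ is not $O(1)$. It gives
$$
\int_0^sb^N_\ell(s,u)\langle q_x(s)-q_x(u),\zeta\rangle
\sum_{y\in\ell}\int_u^sR^N_y(w,u)dw\,du
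=\int_0^s\G^N_\ell(s,w)\langle p_x(w),\zeta\rangle dw ,
$$
which completes the proof. \hfill\qed

\medskip
\noindent{\bf Proof of Proposition \ref{prop-lim}.}
We start with uniqueness. Given two continuous solutions, let $\delta_R(s)$ and
$\delta_C(s)$ be the largest differences between their response and
correlation functions at times up to $s$, and let $\delta=\delta_R+\delta_C$.
At such times the kernels $b_\ell$ and $\G_\ell$ differ by at most
$c\delta(s)$. So \eqref{eqR} gives $\delta_R(s)\le c\int_0^s\delta$, while
\eqref{eqC} gives $\delta_C(s)\le c\delta_R(s)+c\int_0^s\delta$. By Gronwall's
lemma $\delta=0$.

Next, the functions $\ol{R^N_x}$ and $\ol{C^N_x}$ are bounded and
equicontinuous. Let $(R,C)$ be a uniform limit point, and define $b$, $\G$ and
$\La_x$ from it. Each integrand in \eqref{ibp2} is linear in the bounded
variables $R^N$, with coefficients that are Lipschitz functions of $C^N$ and
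$Q^N$. By \eqref{conc}, we may therefore replace $R^N$, $C^N$ and $Q^N$ there
by their averages, at a cost of $O(N^{-1/2})$. Consider the equation of motion
$$
p_x(s)=p_x(0)-\int_0^s\big(\nabla_{q_x}H+\gamma_xp_x\big)du+\sigma_xB_x(s).
$$
Take its scalar product with $B_x(t)/(N\sigma_x)$ and average. The errors are
$O(N^{-1/2}/\sigma_x)=O(N^{-1/4})$. By Lemma \ref{lem-ibp}, the function
$f(s)=\int_0^{s\wedge t}R_x(s,u)du$ thus solves $\La_xf=1_{[0,t]}$, with
$f(0)=0$. As $t$ is arbitrary, $R_x$ is the fundamental solution of $\La_x$,
which is \eqref{eqR}. Taking instead the scalar product with $p_x(t)/N$ yields
\eqref{eqC2}, and $C_x(0,t)=T_xR_x(t,0)$ by \eqref{ibp1}. So $(R,C)$ is a
solution, and by uniqueness the whole sequence converges to it.

By \eqref{conc} and \eqref{ibp2} at $s=t$, the functions $C^N_x$ and
$W^N_{\ell,x}$ converge in probability at fixed times, to the stated limits.
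The convergence is uniform. Indeed, on $\{\Na<4A\}$ their moduli of continuity
are controlled by that of $N^{-1/2}B$, to which the law of large numbers
applies coordinate-wise. Finally, $U^N_\ell(0)\to0$ and
$(U^N_\ell)'=-\sum_{y\in\ell}W^N_{\ell,y}$, while differentiating \eqref{defG}
gives $\frac d{dt}\G_\ell(t,t)=\sum_{y\in\ell}W_{\ell,y}(t)$. \hfill\qed

\medskip
We record that by \eqref{eqC2},
\begin{equation}\label{eqK}
K_x'=2\sum_{\ell\ni x}W_{\ell,x}+2\gamma_x(T_x-K_x).
\end{equation}
Together with $U_\ell'=-\sum_{y\in\ell}W_{\ell,y}$, this gives \eqref{balance}.

\section{Positivity and exponential decay for small values of $\ep$}\label{sec-pos}

For a constant $T$ and $s\ge t$, we measure the violation of FDT at temperature
$T$ by
$$
Z^T_x(s,t)=C_x(s,t)-TR_x(s,t),\qquad Y^T_\ell(s,t)=b_\ell(s,t)-T\G_\ell(s,t).
$$
These functions satisfy a linear system, which underlies the rest of the paper.

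\begin{lem}\label{lem-lin}
For any $T$ and $s\ge t$,
\begin{align}
Y^T_\ell(s,t)&=b_\ell(s,0)+\int_0^tb_\ell(s,u)\sum_{y\in\ell}\int_u^sZ^T_y(w,u)\,dw\,du,\label{eqY}\\
Z^T_x(s,t)&=(T_x-T)P_x(s,t)+\sum_{\ell\ni x}\int_0^s\!\!\int_0^t
R_x(s,u)Y^T_\ell(u\vee w,u\wedge w)R_x(t,w)\,dw\,du .\label{eqZ}
\end{align}
\end{lem}

\prf By \eqref{defb},
$\partial_ub_\ell(s,u)=b_\ell(s,u)\sum_{y\in\ell}\int_u^sC_y(w,u)dw$.
Integrating over $u\in[0,t]$ and subtracting $T$ times \eqref{defG}, we get
\eqref{eqY}. Next, apply \eqref{duh} to $f\equiv1$ with initial time $t$, and
differentiate in $t$. This gives the adjoint equation
\begin{equation}\label{adj}
\partial_tR_x(s,t)=\gamma_xR_x(s,t)+\int_t^sR_x(s,u)\G_x(u,t)du .
\end{equation}
Using it to integrate $\partial_u[R_x(s,u)R_x(t,u)]$ over $u\in[0,t]$, we find
that
$$
R_x(s,t)=P_x(s,t)+\int_0^s\!\!\int_0^tR_x(s,u)\G_x(u\vee w,u\wedge w)R_x(t,w)\,dw\,du .
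$$
Subtracting $T$ times this identity from \eqref{eqC} yields \eqref{eqZ}.
\hfill\qed

\medskip
\noindent{\bf Proof of Proposition \ref{prop-pos}.}
Let $a=1\wedge(T_-/4)$ and assume that $2\ep<a$. Let $t_1>0$ be the supremum of
the times up to which, for all $x$,
\begin{equation}\label{boot}
R_x>0,\qquad|\partial_sR_x|+|\partial_tR_x|\le aR_x .
\end{equation}
Consider times $t\le s\le t_1$. There $R_x(s,t)\ge e^{-a(s-t)}$ and
$\G_\ell\ge0$, so $R_x\le1$ by \eqref{eqR}. Inserting \eqref{eqY} into
\eqref{eqZ} gives $Z^T=S^T+{\mathcal T}Z^T$, where
$$
S^T_x(s,t)=(T_x-T)P_x(s,t)+\int_0^s\!\!\int_0^tR_x(s,u)b_x(u\vee w,0)R_x(t,w)\,dw\,du
$$
and the linear operator ${\mathcal T}$ has a non-negative kernel. If
$\|\cdot\|_s$ denotes the supremum over sites and over times up to $s$, then on
bounded time intervals $\|{\mathcal T}Z\|_s$ is at most a constant times
$\int_0^s\|Z\|_udu$. Hence
\begin{equation}\label{series}
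Z^T=\sum_{n\ge0}{\mathcal T}^nS^T ,
\end{equation}
and if $S^T$ is of one sign, then $Z^T$ has the same sign.

Since $S^{T_-}\ge0$, we get $C_x\ge T_-R_x$, and then $T_-\G_\ell\le b_\ell$ by
\eqref{eqY}. Moreover, for $\tau=s-t$,
\begin{equation}\label{bdec}
b_\ell(s,t)\le\ep\exp\Big(-2T_-\int_0^\tau(\tau-u)e^{-au}du\Big)
\le\ep\exp\Big(\frac{2T_-}{a^2}-\frac{2T_-\tau}a\Big)\le c\ep e^{-8\tau}.
\end{equation}
By \eqref{boot}, both $R_x(u,t)\le e^{s-u}R_x(s,t)$ and
$R_x(s,u)\le e^{u-t}R_x(s,t)$ for $t\le u\le s$. So \eqref{eqR}, \eqref{adj} and
\eqref{bdec} yield $|\partial_sR_x|+|\partial_tR_x|\le c\ep R_x$. When
$c\ep<a$ this strictly improves on \eqref{boot}, so $t_1=\infty$ by continuity.
It also shows that $R_x(s,t)\ge e^{-c\ep(s-t)}$.

It remains to bound $C_x/R_x$ from above. From $R_x(s,u)\le e^uR_x(s,0)$ and
\eqref{bdec}, the integral in $S^T_x$ is at most
$c\ep R_x(s,0)R_x(t,0)\le c\ep P_x(s,t)$. Thus $S^T\le0$ for $T=T_++c\ep$, and
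$Z^T\le0$ by \eqref{series}. \hfill\qed

\medskip
The same argument applies to the equilibrium equation.

\begin{lem}\label{lem-fdt}
If $\ep$ is small and $T\in\II$, then \eqref{fdt} has a unique solution on
$\R_+$. It satisfies $e^{-c\ep\tau}\le\rho_T(\tau)\le1$ and
$0<k_T(\tau)\le c\ep e^{-8\tau}$. For $T,T'\in\II$,
$$
|\rho_T(\tau)-\rho_{T'}(\tau)|\le c\ep e^\tau|T-T'|,\qquad
|\kappa(T)-\kappa(T')|\le c\ep|T-T'|,
$$
and $\kappa(T)=\frac{\sqrt\pi}4\ep T^{-3/2}(1+O(\ep))$.
\end{lem}

\prf Local existence and uniqueness follow by Picard iteration. As long as
$\rho_T>0$ and $|\rho_T'|\le a\rho_T$, the computation in \eqref{bdec} gives
$k_T\le c\ep e^{-8\tau}$, whence $-c\ep\rho_T\le\rho_T'\le0$. These bounds
therefore persist and the solution is global. They imply that
$|k_T(\tau)-\frac\ep Te^{-T\tau^2}|\le c\ep^2\tau^3e^{-8\tau}$, which gives the
asymptotics of $\kappa$.

Let $f=\rho_T-\rho_{T'}$ and $M=\sup_\tau e^{-\tau}|f(\tau)|$. Then
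$|k_T-k_{T'}|\le c\ep e^{-6\tau}(|T-T'|+M)$, while
$f'+2d\,k_T*f=-2d(k_T-k_{T'})*\rho_{T'}$ and $f(0)=0$. The fundamental solution
of this linear equation is $\rho_T\in[0,1]$, so
$|f(\tau)|\le c\ep\tau(|T-T'|+M)$. For small $\ep$ we deduce that
$M\le c\ep|T-T'|$, and both Lipschitz bounds follow. \hfill\qed

\section{Getting local equilibrium}\label{sec-loc}

Hereafter $\ep$ is small, and we use \eqref{maxp} and \eqref{decay} without
further mention. With $|x-y|$ the graph distance, we measure the temperature
gradient by
\begin{gather*}
g_x(t)=\sum_{y\sim x}|K_y(t)-K_x(t)|+1_{x\in\partial}|K_x(t)-T_x|,\\
\om_x(t)=e^{-t}+\sum_ye^{-|x-y|}\int_0^te^{-(t-u)}g_y(u)du .
\end{gather*}
Set also $\wom_x(t)=\om_x(t)+e^{-{\rm dist}(x,\partial)}$, where the last term
is zero on the torus. Both $\om$ and $\wom$ are at most $c$, and
\begin{equation}\label{slow}
\om_y(u)\le e^{|x-y|+t-u}\om_x(t),\qquad u\le t .
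\end{equation}

\subsection{The violation of FDT is bounded by the gradient}
For $s\ge t$, let
$$
I_{\ell,x}(s,t)=\int_0^t\big[b_\ell(s,u)R_x(t,u)-\G_\ell(s,u)C_x(t,u)\big]du,
\qquad I_x=\sum_{\ell\ni x}I_{\ell,x}.
$$
Then $W_{\ell,x}(t)=I_{\ell,x}(t,t)$, and for every value of $T$,
\begin{equation}\label{eqI}
I_{\ell,x}(s,t)=\int_0^t\big[Y^T_\ell(s,u)R_x(t,u)-\G_\ell(s,u)Z^T_x(t,u)\big]du .
\end{equation}
For $s>t$, equation \eqref{eqC2} reads
$\partial_sC_x(s,t)+\gamma_xC_x(s,t)+\int_t^s\G_x(s,u)C_x(u,t)du=I_x(s,t)$.
Hence,
$$
C_x(s,t)=K_x(t)R_x(s,t)+\int_t^sR_x(s,u)I_x(u,t)du .
$$
Setting
$$
m_x(t)=\sup_{s\ge t}e^{s-t}|I_x(s,t)|,\qquad z^T_x(t)=\sup_{s\ge t}|Z^T_x(s,t)|,
$$
we deduce from this and from \eqref{eqK} that
\begin{equation}\label{zm}
z^T_x\le|K_x-T|+m_x,\qquad|K_x'|\le2m_x+2\ep g_x .
\end{equation}

\begin{lem}\label{lem-viol}
We have $g_x\le c\om_x$ and $|K_x'|\le c\ep\om_x$. Further, for $T=K_x(t)$, any
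site $y$, any $\ell\ni y$ and $0\le u\le s\le t$,
\begin{gather}
z^T_x(u)\le c\ep e^{t-u}\om_x(t),\qquad z^T_y(u)\le ce^{|x-y|+t-u}\om_x(t),\label{zbd}\\
|Y^T_\ell(s,u)|\le c\ep e^{|x-y|+t-s}e^{-6(s-u)}\om_x(t).\label{ybd}
\end{gather}
\end{lem}

\prf By \eqref{eqY}, for any $T$ and $s\ge u$,
\begin{equation}\label{y0}
|Y^T_\ell(s,u)|\le c\ep e^{-8s}+c\ep\int_0^ue^{-7(s-w)}\sum_{y\in\ell}z^T_y(w)dw .
\end{equation}
Inserting this into \eqref{eqI} gives
\begin{equation}\label{m0}
m_x(t)\le c\ep e^{-6t}+c\ep\int_0^te^{-6(t-w)}\sum_{|y-x|\le1}z^T_y(w)dw .
\end{equation}
Fix $t_*<\infty$, and let $M$ be the supremum of $m_x(t)/\om_x(t)$ over all $x$
and $t\le t_*$. It is finite, because $m_x\le c\ep$ and $\om_x\ge e^{-t}$. Take
$T=K_x(t)$. For $|y-x|\le1$ and $w\le t\le t_*$, by \eqref{zm} and
\eqref{slow},
$$
z^T_y(w)\le g_x(w)+m_y(w)+2\int_w^t(m_x+\ep g_x)
\le g_x(w)+c(1+M)e^{t-w}\om_x(t).
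$$
So \eqref{m0} implies that $M\le c\ep(1+M)$. For small $\ep$ we conclude that
$m_x\le c\ep\om_x$ at all times.

The bound $g_x(t)\le c\om_x(t)$ is trivial for $t\le1$. If $t\ge1$ and
$u\in[t-1,t]$, then by \eqref{zm},
$$
g_x(t)\le g_x(u)+c\sum_{|y-x|\le1}\int_{t-1}^t(m_y+\ep g_y)\le g_x(u)+c\om_x(t),
$$
and the bound follows upon averaging over $u$. Now \eqref{zm} gives
$|K_x'|\le c\ep\om_x$ and then the first bound in \eqref{zbd}. For the second,
note that $z^T_y\le z^{K_y(t)}_y+|K_y(t)-K_x(t)|$. Summing $g\le c\om$ along a
shortest path from $x$ to $y$ shows that the last term is at most
$ce^{|x-y|}\om_x(t)$. Finally, \eqref{ybd} follows from \eqref{y0},
\eqref{zbd} and $e^{-s}\le e^{t-s}\om_x(t)$. \hfill\qed

\subsection{The response is close to its equilibrium value}

\begin{lem}\label{lem-loc}
For $T=K_x(t)$, any site $y$, any $\ell\ni x$ and $0\le u\le s\le t$,
\begin{align}
|R_y(s,u)-\rho_T(s-u)|&\le c\ep e^{|x-y|+t-u}\,\wom_x(t),\label{Rloc}\\
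|\G_\ell(t,u)-k_T(t-u)|&\le c\ep e^{-6(t-u)}\,\wom_x(t).\label{Gloc}
\end{align}
\end{lem}

\prf Fix $x$ and $t$. Let $\delta_y(s,u)=R_y(s,u)-\rho_T(s-u)$, and let $M$ be
the supremum of $e^{-|x-y|-(t-u)}|\delta_y(s,u)|$ over all $y$ and
$0\le u\le s\le t$. Write $\om=\om_x(t)$. By \eqref{zbd},
$$
|C_y(s,u)-T\rho_T(s-u)|\le ce^{|x-y|+t-u}(\om+M).
$$
The function $Tk_T$ is given by \eqref{defb} with $T\rho_T$ in place of $C_y$.
Since $|e^{-\alpha}-e^{-\beta}|\le|\alpha-\beta|\max(e^{-\alpha},e^{-\beta})$,
it follows that for $\ell\ni y$,
$$
|b_\ell(s,u)-Tk_T(s-u)|\le c\ep e^{-8(s-u)}(s-u)^2e^{|x-y|+t-u}(\om+M).
$$
Combining this with $T\G_\ell=b_\ell-Y^T_\ell$ and \eqref{ybd}, we get
\begin{equation}\label{G1}
|\G_\ell(s,u)-k_T(s-u)|\le c\ep e^{|x-y|+t-s}e^{-6(s-u)}(\om+M).
\end{equation}
Subtracting \eqref{fdt} from \eqref{eqR} gives $\delta_y(u,u)=0$ and
\begin{multline*}
\partial_s\delta_y(s,u)+2d\int_u^sk_T(s-w)\delta_y(w,u)dw\\
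=-\gamma_yR_y(s,u)-\int_u^s\big[\G_y(s,w)-2dk_T(s-w)\big]R_y(w,u)dw .
\end{multline*}
Sites outside $\partial$ have $2d$ neighbors and $\gamma_y=0$. So by
\eqref{G1}, the right side is at most
$c\ep e^{|x-y|+t-s}(\om+M)+c\ep1_{y\in\partial}$ in absolute value. The
fundamental solution of the left side is $\rho_T\in[0,1]$. Integrating over
$s$, we find that $M\le c\ep(\wom_x(t)+M)$. For small $\ep$ this proves
\eqref{Rloc}, and then \eqref{G1} gives \eqref{Gloc}. \hfill\qed

\section{Study of the energy current}\label{sec-cur}

We now obtain the local form of Fourier's law.

\begin{prop}\label{prop-cur}
There are functions $\psi_x(t)=O(\ep^2\om_x(t))$ such that for $y\sim x$,
\begin{equation}\label{grad}
j_{xy}=\Phi(K_x)-\Phi(K_y)+\psi_x-\psi_y+O(\ep\,\om_x\wom_x).
\end{equation}
Further,
\begin{equation}\label{cond}
j_{xy}=A_{xy}(K_x-K_y)+O(\ep^2\om_x),
\end{equation}
where $0\le A_{xy}(t)\le c\ep$ for all $t$, and $A_{xy}(t)\ge\ep/c$ for $t\ge1$.
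In particular, $|j_{xy}|\le c\ep\om_x$.
\end{prop}

\prf Fix $t$ and $\ell=\{x,y\}$, and set $T=K_x(t)$ and $T'=K_y(t)$. We use
\eqref{eqI} at $s=t$, with the same $T$ for both ends of $\ell$. Since
$Z^T_y=Z^{T'}_y+(T'-T)R_y$, we obtain the exact formula
\begin{multline}\label{exact}
j_{xy}(t)=A_{xy}(t)(T-T')+\frac12\int_0^t\big[\G_\ell\,(Z^T_x-Z^{T'}_y)\big](t,u)du\\
+\frac12\int_0^t\big[Y^T_\ell\,(R_y-R_x)\big](t,u)du ,
\end{multline}
with $A_{xy}(t)=\frac12\int_0^t\G_\ell(t,u)R_y(t,u)du$. By \eqref{ybd} and
\eqref{Rloc}, the last term of \eqref{exact} is $O(\ep^2\om_x\wom_x)$. By the
first bound of \eqref{zbd}, applied at $x$ and at $y$, the middle term is
$O(\ep^2\om_x)$. This proves \eqref{cond}, and clearly $0\le A_{xy}\le c\ep$.
For $t\ge1$ and $u\in[t-\frac12,t]$, restrict the outer integral that defines
$\G_\ell(t,u)$ to $[t-1,t-\frac12]$. There $b_\ell\ge\ep e^{-2T_+}$, so
$\G_\ell(t,u)\ge\ep/c$. Hence $A_{xy}(t)\ge\ep/c$.

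Turning to \eqref{grad}, define
$$
\psi_x(t)=\frac12\int_0^tk_{K_x(t)}(t-u)\,Z^{K_x(t)}_x(t,u)du ,
$$
which is $O(\ep^2\om_x)$ by \eqref{zbd}. Applying \eqref{Gloc} and \eqref{zbd}
at $x$ and at $y$ shows that the middle term of \eqref{exact} is
$\psi_x-\psi_y+O(\ep^2\om_x\wom_x)$. By Lemma \ref{lem-loc} we also have that
$A_{xy}=\kappa(T)+O(\ep\wom_x)$, the contribution of $\tau>t$ to \eqref{kappa}
being $O(\ep e^{-8t})$. Finally, $|T-T'|\le c\om_x$, and by Lemma \ref{lem-fdt},
$\kappa(T)(T-T')=\Phi(T)-\Phi(T')+O(\ep|T-T'|^2)$. \hfill\qed

\medskip
To control the error in \eqref{grad} we need an $L^2$ bound on $\om$. It is
convenient to use the temperature $\theta_x$ that corresponds to the conserved
quantity. That is, we define $\theta_x>0$ by
$$
E_x=\Ea_x(\theta_x),\qquad\Ea_x(T)=\frac T2-\frac{\ep\deg(x)}{2T},
$$
noting that $\Ea_x=\Ea$ on the torus. As $b_\ell(t,t)=\ep$, we have that
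$E_x-\Ea_x(K_x)=\frac1{2K_x}\sum_{\ell\ni x}Y^{K_x}_\ell(t,t)$. Since
$\Ea_x'\ge\frac12$, it follows from \eqref{ybd} that
\begin{equation}\label{theta}
|\theta_x-K_x|\le c\ep\om_x .
\end{equation}
Also $E_x\ge\Ea_x(T_-)$ by Proposition \ref{prop-pos}, so $\theta_x\in\II$.

\begin{lem}\label{lem-diss}
For $T_*\in\II$, let
$F(t)=\sum_x\int_{T_*}^{\theta_x(t)}(u-T_*)\Ea_x'(u)du$. Then, for all
$\nu\in[0,1]$ and $t\ge0$,
\begin{multline*}
e^{\nu t}F(t)+\frac\ep c\int_0^te^{\nu s}\sum_x\om_x(s)^2ds\\
\le c|\Lambda|+\int_0^te^{\nu s}\Big[\nu F(s)+\sum_x\gamma_x(T_x-T_*)(T_x-K_x(s))\Big]ds .
\end{multline*}
\end{lem}

\prf By \eqref{balance},
$$
F'=-\sum_{\{x,y\}}j_{xy}(\theta_x-\theta_y)+\sum_x\gamma_x(\theta_x-T_*)(T_x-K_x),
$$
where the first sum is over bonds. From \eqref{cond} and \eqref{theta},
$$
j_{xy}(\theta_x-\theta_y)\ge\frac\ep c(K_x-K_y)^2-c\ep^2\om_x^2-c\ep e^{-2t},
$$
with the last term covering the times $t\le1$. For $x\in\partial$, we write
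$\theta_x-T_*=(T_x-T_*)-(T_x-K_x)+O(\ep\om_x)$. Altogether,
$$
F'+\frac\ep c\sum_xg_x^2\le c\ep^2\sum_x\om_x^2+c\ep|\Lambda|e^{-2t}
+\sum_x\gamma_x(T_x-T_*)(T_x-K_x).
$$
By Young's convolution inequality in space and time,
$$
\int_0^te^{\nu s}\sum_x\om_x^2\,ds\le c|\Lambda|+c\int_0^te^{\nu s}\sum_xg_x^2\,ds .
$$
We multiply the differential inequality by $e^{\nu t}$ and integrate, using
$F(0)\le c|\Lambda|$. For small $\ep$, the term of order $\ep^2$ is absorbed by
the left side. \hfill\qed

\section{Long time and large scale behavior}\label{sec-main}

\noindent{\bf Proof of Theorem \ref{thm-eq}.}
By \eqref{balance}, the average of $E_x(t)$ over the torus equals $\Ea(T_*)$ at
all times. In particular, $T_*\in\II$. The function $F$ of Lemma
\ref{lem-diss} is comparable to $\sum_x(\theta_x-T_*)^2$, and hence to
$\sum_x(E_x-\Ea(T_*))^2$. By \eqref{theta}, $|E_x-E_y|\le c\om_x$ for
$y\sim x$. So the discrete Poincar\'e inequality gives
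$F\le cL^2\sum_x\om_x^2$. Applying Lemma \ref{lem-diss} with
$\nu=\ep/(c'L^2)$ for a large enough constant $c'$, we obtain
$$
F(t)\le c|\Lambda|e^{-\nu t},\qquad
\ep\int_0^\infty e^{\nu s}\sum_x\om_x(s)^2ds\le c|\Lambda| .
$$
By \eqref{slow}, $\om_x(t)^2\le e^2\int_t^{t+1}\om_x(s)^2ds$, so
$\ep\sum_x\om_x(t)^2\le c|\Lambda|e^{-\nu t}$. In view of \eqref{theta}, this
proves the stated bound. Now $K_x\to T_*$ and $\wom_x=\om_x\to0$. The limits
of $R_x$ and $U_\ell$ thus follow from Lemmas \ref{lem-fdt} and \ref{lem-loc},
and that of $C_x$ follows from \eqref{zbd}. \hfill\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm-heat}.}
Here $\ep$ is fixed and the constants may depend on it. For a function
$f_x(t)$, write $f^L(t,z)=f_{\lfloor Lz\rfloor}(L^2t)$, and let $\|\cdot\|$ be
the norm of $L^2([0,t_*]\times\T^d)$. Lemma \ref{lem-diss} with $\nu=0$ gives
\begin{equation}\label{oml}
\|\om^L\|\le c/L .
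\end{equation}
Since $|E_x-E_y|\le c\om_x$ for $y\sim x$, it follows that
$\|E^L(\cdot,\cdot+h)-E^L\|\le c(|h|+1/L)$ for $h\in\R^d$. Since
$|j_{xy}|\le c\om_x$, it follows from \eqref{balance} and \eqref{oml} that each
spatial Fourier coefficient of $E^L$ is $\frac12$-H\"older in time, uniformly
in $L$. The sequence $E^L$ is thus relatively compact in $L^2$. Write a limit
point as $\Ea(\Theta)$, with $\Theta$ taking values in $\II$. By \eqref{theta}
and \eqref{oml}, $K^L\to\Theta$ along the same subsequence.

Let $\varphi$ be a smooth function on $\T^d$, with
$\varphi_x=\varphi(x/L)$, and let $\Delta_L\varphi_x=L^2\sum_{y\sim x}(\varphi_y-\varphi_x)$.
By \eqref{balance}, \eqref{grad} and summation by parts,
$$
\frac d{dt}\,L^{-d}\sum_xE_x(L^2t)\varphi_x
=L^{-d}\sum_x\big[\Phi(K_x)+\psi_x\big](L^2t)\,\Delta_L\varphi_x+r_L(t),
$$
where $|r_L(t)|\le cL^{1-d}\|\nabla\varphi\|_\infty\sum_x\om_x(L^2t)^2$. By
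\eqref{oml}, $\int_0^{t_*}|r_L|\le c\|\nabla\varphi\|_\infty/L$ and
$\|\psi^L\|\le c/L$. Since $E_x(0)=T^0(x/L)/2$, we conclude that for almost
every $t$,
$$
\int_{\T^d}\Ea(\Theta(t))\varphi=\frac12\int_{\T^d}T^0\varphi
+\int_0^t\!\!\int_{\T^d}\Phi(\Theta)\Delta\varphi ,
$$
which is the weak form of \eqref{heat}.

Uniqueness follows by the classical argument of Oleinik. Given two
$\II$-valued weak solutions $\Theta$ and $\Theta'$, set
$v(t)=\int_0^t[\Phi(\Theta)-\Phi(\Theta')]$. Then
$\Delta v=\Ea(\Theta)-\Ea(\Theta')$, so
$$
\int_0^t\!\!\int_{\T^d}\big[\Ea(\Theta)-\Ea(\Theta')\big]\big[\Phi(\Theta)-\Phi(\Theta')\big]
=-\frac12\int_{\T^d}|\nabla v(t)|^2\le0 .
$$
As $\Ea$ and $\Phi$ are strictly increasing, $\Theta=\Theta'$. Hence the whole
sequence converges.

Finally, the rescaled currents $L\,j_{x,x+{\bf e}_i}(L^2t)$ are bounded in
$L^2$ by \eqref{oml}. Testing \eqref{grad} against a smooth function and
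summing by parts as before, we identify their weak limit as
$-\partial_i\Phi(\Theta)$. \hfill\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm-four}.}
Write $\langle f\rangle=\frac1t\int_0^tf(s)ds$, and let $o(1)$ denote terms
which vanish as $t\to\infty$ with $L$ fixed. Set $J=\langle j_{12}\rangle$ and
$S=\sum_x\langle\om_x^2\rangle$. The energies $E_x$ are bounded, so by
\eqref{balance}, for all $1\le x<L$,
$$
\langle j_{x,x+1}\rangle=J+o(1),\qquad
\ep\langle T_1-K_1\rangle=J+o(1),\qquad\ep\langle T_L-K_L\rangle=-J+o(1).
$$
Lemma \ref{lem-diss} with $\nu=0$ therefore gives
$\ep S\le c|J||T_1-T_L|+o(1)$. On the other hand, summing
$|j_{x,x+1}|\le c\ep\om_x$ over $x$ gives $(L-1)|J|\le c\ep\sqrt{LS}+o(1)$.
Consequently,
\begin{equation}\label{Sbd}
\limsup_{t\to\infty}S\le\frac{c(T_1-T_L)^2}L .
\end{equation}
Next, we sum \eqref{grad} over the bonds between $1$ and $x$, and average in
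time. By the Cauchy--Schwarz inequality,
$\sum_y\langle\om_y\wom_y\rangle\le S+c\sqrt S$, while each
$\langle|\psi_y|\rangle$ is at most $c\ep^2\sqrt S$. For $y\in\partial$, also
$|\Phi(K_y)-\Phi(T_y)|\le c\ep g_y\le c\ep\om_y$. Thus, for $1\le x\le L$,
$$
(x-1)J=\Phi(T_1)-\langle\Phi(K_x)\rangle+O\big(\ep(S+\sqrt S)\big)+o(1).
$$
At $x=L$ we may replace $\langle\Phi(K_L)\rangle$ by $\Phi(T_L)$, and
\eqref{Sbd} then yields the first claim. Substituting the resulting value of
$J$ in the last display yields the second. \hfill\qed

\begin{thebibliography}{99}

\bibitem{AB} A. Auffinger and R. Biswas. Langevin dynamics of non-reciprocally
coupled spherical spin glasses. arXiv:2610.38230.

\bibitem{BDG} G. Ben Arous, A. Dembo and A. Guionnet. Cugliandolo--Kurchan
equations for dynamics of spin-glasses. \emph{Probab. Theory Related Fields}
{\bf 136} (2006), 619--660.

\bibitem{BO} C. Bernardin and S. Olla. Fourier's law for a microscopic model of
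heat conduction. \emph{J. Stat. Phys.} {\bf 121} (2005), 271--289.

\bibitem{BGS} T. Bodineau, I. Gallagher and L. Saint-Raymond. From hard sphere
dynamics to the Stokes--Fourier equations: an $L^2$ analysis of the
Boltzmann--Grad limit. \emph{Ann. PDE} {\bf 3} (2017).

\bibitem{Bog} V. I. Bogachev. \emph{Gaussian Measures}. Amer. Math. Soc., 1998.

\bibitem{BLL} F. Bonetto, J. L. Lebowitz and J. Lukkarinen. Fourier's law for a
harmonic crystal with self-consistent stochastic reservoirs. \emph{J. Stat.
Phys.} {\bf 116} (2004), 783--813.

\bibitem{BLR} F. Bonetto, J. L. Lebowitz and L. Rey-Bellet. Fourier's law: a
challenge to theorists. In \emph{Mathematical Physics 2000}, Imperial College
Press, 2000, 128--150.

\bibitem{BK} J. Bricmont and A. Kupiainen. Towards a derivation of Fourier's
law for coupled anharmonic oscillators. \emph{Comm. Math. Phys.} {\bf 274}
(2007), 555--626.

\bibitem{CLO} G. Canestrari, C. Liverani and S. Olla. Heat equation from a
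deterministic dynamics. arXiv:2310.13338.

\bibitem{CKP} L. F. Cugliandolo, J. Kurchan and L. Peliti. Energy flow, partial
equilibration, and effective temperatures in systems with slow dynamics.
\emph{Phys. Rev. E} {\bf 55} (1997), 3898--3914.

\bibitem{CL} L. F. Cugliandolo and P. Le Doussal. Large time nonequilibrium
dynamics of a particle in a random potential. \emph{Phys. Rev. E} {\bf 53}
(1996), 1525--1552.

\bibitem{CLN} L. F. Cugliandolo, G. S. Lozano and N. Nessi. Non equilibrium
dynamics of isolated disordered systems: the classical Hamiltonian $p$-spin
model. \emph{J. Stat. Mech.} (2017), 083301.

\bibitem{DGM} A. Dembo, A. Guionnet and C. Mazza. Limiting dynamics for
spherical models of spin glasses at high temperature. \emph{J. Stat. Phys.}
{\bf 128} (2007), 847--881.

\bibitem{DS} A. Dembo and E. Subag. Dynamics for spherical spin glasses: Gibbs
distributed initial conditions. arXiv:2503.23342.

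\bibitem{DHM} Y. Deng, Z. Hani and X. Ma. Hilbert's sixth problem: derivation
of fluid equations via Boltzmann's kinetic theory. arXiv:2503.01800.

\bibitem{DL} D. Dolgopyat and C. Liverani. Energy transfer in a fast-slow
Hamiltonian system. \emph{Comm. Math. Phys.} {\bf 308} (2011), 201--225.

\bibitem{FM} S. Franz and M. M\'ezard. On mean field glassy dynamics out of
equilibrium. \emph{Physica A} {\bf 210} (1994), 48--72.

\bibitem{GQS} Y. Gu, X.-L. Qi and D. Stanford. Local criticality, diffusion and
chaos in generalized Sachdev--Ye--Kitaev models. \emph{J. High Energy Phys.}
(2017), no. 5, 125.

\bibitem{GM} A. Guionnet and C. Mazza. Long time behaviour of the solution to
non-linear Kraichnan equations. \emph{Probab. Theory Related Fields} {\bf 131}
(2005), 493--518.

\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling Limits of Interacting
Particle Systems}. Springer, 1999.

\bibitem{LLP} S. Lepri, R. Livi and A. Politi. Thermal conduction in classical
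low-dimensional lattices. \emph{Phys. Rep.} {\bf 377} (2003), 1--80.

\bibitem{RLL} Z. Rieder, J. L. Lebowitz and E. Lieb. Properties of a harmonic
crystal in a stationary nonequilibrium state. \emph{J. Math. Phys.} {\bf 8}
(1967), 1073--1078.

\bibitem{SJB} X.-Y. Song, C.-M. Jian and L. Balents. Strongly correlated metal
built from Sachdev--Ye--Kitaev models. \emph{Phys. Rev. Lett.} {\bf 119}
(2017), 216601.

\end{thebibliography}

\end{document}
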